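\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{qu}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\bl}[1]{b_{#1}^{(2)}}
\newcommand{\hp}{\widehat p}
\newcommand{\vb}{\mathrm{vb}}
\newcommand{\Nov}{\mathrm{Nov}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\RR}{\mathbf R}
\newcommand{\UU}{\mathbf U}
\newcommand{\WW}{\mathbf W}
\renewcommand{\hat}{\widehat}

\begin{document}

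\title{Profinite recognition of direct products and a conjecture of Bridson}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Bridson's conjecture that direct products of free groups are profinitely rigid among finitely presented, residually finite groups, and we allow surface groups as factors. This follows from two general results. First, a finitely presented, residually finite group with the profinite completion of a product of finitely presented, residually finite groups with positive first $L^2$-Betti number is itself a direct product. Second, an epimorphism with finitely generated kernel from the profinite completion of a finitely generated group onto that of a free or surface group comes from an epimorphism of abstract groups. We also determine all finitely generated, residually finite groups with the profinite completion of a product of two free groups, and show that the Stallings--Bieri groups are profinitely rigid among finitely presented, residually finite groups.
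\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks when the finite quotients of a group reveal that it is a direct product, and when they determine the factors. We write $\hat G$ for the profinite completion of $G$. A \textbf{surface group} is the fundamental group of a closed, connected surface of negative Euler characteristic. The letters $S$ and $S_i$ always denote either a surface group or a non-abelian free group of finite rank.

\subsection{Direct products of free and surface groups}

Let $F$ be a non-abelian free group of finite rank. Platonov and Tavgen \cite{PT} found proper finitely generated subgroups of $F\times F$ whose inclusions induce isomorphisms of profinite completions. None of these is finitely presented \cite{BR}. Bridson conjectured that direct products of free groups become profinitely rigid once one compares them only with finitely presented, residually finite groups \cite[Conjecture 7]{Bri}. Fruchter and Morales \cite{FM} proved this, together with its analogue for surface groups, when the competing group is assumed to be residually free. We remove that assumption.

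\begin{mainthm}[Theorem \ref{rigid2}]\label{rigid}
Let $\Gamma=S_1\times\dots\times S_n\times\Z^k$, and let $G$ be a finitely generated, residually finite group with $\hat G\cong\hat\Gamma$.
\begin{enumerate}
\item If $G$ is finitely presented, then $G\cong\Gamma$.
\item In general, there is an embedding $G\hookrightarrow\Gamma$ that induces an isomorphism of profinite completions.
\end{enumerate}
\end{mainthm}

For two free factors, it follows that the construction of Platonov and Tavgen accounts for every failure of rigidity.

\begin{maincor}\label{genus}
Let $F,F'$ be non-abelian free groups of finite rank, and let $G$ be a finitely generated, residually finite group with $\hat G\cong\hat F\times\hat{F'}$. Then $G$ is the fibre product of two epimorphisms $F\to Q\leftarrow F'$, where $Q$ is finitely presented, $\hat Q=1$ and $H_2(Q;\Z)=0$.
\end{maincor}

Conversely, such fibre products have this completion by the Platonov--Tavgen criterion \cite{PT,Bri}. Products that are rigid among finitely presented groups but not among finitely generated ones were found earlier by Bridson, Reid and Spitler \cite{BRS}. Their factors are certain Seifert fibred groups.

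\subsection{Recognising direct products}

The splitting in Theorem \ref{rigid} holds for a much larger class of factors.

\begin{mainthm}[Theorem \ref{split2}]\label{split}
Let $L_1,\dots,L_n$ be finitely presented, residually finite groups with $\bl1(L_i)>0$. Let $G$ be a finitely presented, residually finite group with
\[\hat G\cong\hat{L_1}\times\dots\times\hat{L_n}\times\hat\Z^k.\]
Then $G\cong G_1\times\dots\times G_n\times\Z^k$, where $\hat{G_i}\cong\hat{L_i}$ for every $i$.
\end{mainthm}

The hypothesis $\bl1>0$ holds for non-abelian limit groups, for groups of deficiency at least two, and for free products of two infinite groups. It cannot be dropped: the finitely presented fibre products of Bridson and Grunewald \cite{BG} are directly indecomposable and have the completion of the direct square of a hyperbolic group. The examples of \cite{PT} show that finite presentability of $G$ cannot be dropped either.

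\subsection{Fibrations over free and surface groups}

The factors are identified by the next theorem. A profinite group is called finitely generated if it is topologically finitely generated.

\begin{mainthm}[Theorem \ref{fib2}]\label{fib}
Let $G$ be a finitely generated group, and let $\pi\colon\hat G\to\hat S$ be a continuous epimorphism with finitely generated kernel. Then there is an epimorphism $f\colon G\to S$ with $\ker\hat f=\ker\pi$.
\end{mainthm}

Thus any finitely generated group with the finite quotients of a surface bundle over a hyperbolic surface maps onto the fundamental group of the base. Results of this kind were known for K\"ahler groups \cite{HLPSV}, where Hodge theory supplies the map.

Theorem \ref{fib} also applies to subdirect products. Recall that the Stallings--Bieri group $\SB_n$ is the kernel of the map $F_2^n\to\Z$ sending each standard generator to $1$. It is of type $\mathrm F_{n-1}$ but not of type $\mathrm F_n$.

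\begin{maincor}\label{sub}
Let $G$ be a finitely generated, residually finite group.
\begin{enumerate}
\item Suppose that $\hat G\cong\hat\Gamma$, where $\Gamma$ is a finitely presented subgroup of a direct product of finitely many free groups and orientable surface groups. Then $G$ embeds in such a product. In particular, $G$ is residually free.
\item If $G$ is finitely presented and $\hat G\cong\hat{\SB_n}$ with $n\ge3$, then $G\cong\SB_n$.
\end{enumerate}
\end{maincor}

\subsection{Methods and earlier work}

Theorem \ref{split} is proved in Section \ref{s:split}, independently of the later sections. We compare the growth of $b_1$ along two chains of subgroups with the same intersection. This shows that the projections of $G$ have the expected profinite completions, and is related to the rank gradient arguments of \cite[Section 4]{FM}. A vanishing theorem of S\'anchez-Peralta \cite{SP} then gives an $L^2$ version of the Baumslag--Roseblade theorem \cite{BR}, which forces $G$ to be the whole product.

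The case of one free factor in Theorem \ref{rigid} is Remeslennikov's question \cite[Question 15]{NRR}. Published work answers it only under extra hypotheses, for instance for limit groups \cite{Wil1}; see \cite{JM} for surface groups. We therefore prove what we need about a single factor in Sections \ref{s:prop} and \ref{s:hom}. Following an idea of Jaikin-Zapirain \cite{JZ2}, we study the image of $G$ in the pro-$p$ completion of $S$. Using Kielak's work \cite{Kie}, we show that this image is virtually free-by-cyclic. For parafree groups, that conclusion was obtained under homological or coherence hypotheses in \cite{Fis,FK,FLS}. We then recognise the image by its virtual second Betti number, as is done for limit groups in \cite{FM}, using theorems of Linton \cite{Lin}, Wise \cite{Wis} and Wilton \cite{Wil2}.

\section{Preliminaries}

\subsection{Profinite groups}

Bold letters denote profinite groups, and $G_{\hp}$ is the pro-$p$ completion of $G$. We write $b_i(G)$ for the rational Betti numbers. If $G$ is finitely generated and $\WW\le\hat G$ is open, then $b_1(\WW)$ denotes the first Betti number of the corresponding subgroup of $G$. For every prime $p$, it equals the $\Z_p$-rank of the pro-$p$ abelianisation of $\WW$.

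\begin{lem}\label{index}
Let $G$ and $L$ be finitely generated, and let $\pi\colon\hat G\to\hat L$ be a continuous epimorphism with finitely generated kernel $\RR$. Let $\WW_0$ be an open normal subgroup of $\hat G$, and put $m=[\RR:\RR\cap\WW_0]$. There is a constant $d$ such that, for every open $\UU\le\hat L$, the group $\WW=\WW_0\cap\pi^{-1}(\UU)$ satisfies
\[[\hat G:\WW]=m\,[\hat L:\pi(\WW)]\qquad\text{and}\qquad b_1(\WW)\le d+b_1(\pi(\WW)).\]
\end{lem}

\begin{proof}
The kernel of $\pi|_{\WW}$ is $\RR\cap\WW_0$, whatever $\UU$ is. It is open in $\RR$, so it is generated by some finite number $d$ of elements.
\end{proof}

\begin{lem}\label{abelian}
Let $f\colon G\to\Pi$ be a homomorphism of finitely generated groups. Suppose that $\hat f$ is onto and that its kernel is a direct factor $\mathbf Z\cong\hat\Z^k$ of $\hat G$. Then there is $h\colon G\to\Z^k$ such that $(f,h)\colon G\to\Pi\times\Z^k$ induces an isomorphism of profinite completions.
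\end{lem}

\begin{proof}
Completion is exact on finitely generated abelian groups. Hence $H_1(G;\Z)\to H_1(\Pi;\Z)$ is onto, and the completion of its kernel $A$ is the direct summand $\mathbf Z$ of the abelianisation of $\hat G$. So $A\cong\Z^k$ is pure in $H_1(G;\Z)$, and is therefore a direct summand. Let $h$ be given by a retraction onto $A$. Then $\hat h$ restricts to an isomorphism on $\mathbf Z$.
\end{proof}

\subsection{$L^2$-Betti numbers}

We refer to \cite{Luc2} for the basic properties of $L^2$-Betti numbers and of the dimension function over the von Neumann algebra $\mathcal N(G)$. A \emph{chain} is a descending sequence of finite-index normal subgroups.

\begin{thm}[{\cite{Luc1}, \cite[Theorem 1.1]{LO}}]\label{approx}
Let $(G_i)$ be a chain in $G$ with intersection $K$.
\begin{enumerate}
\item If $G$ is finitely presented, then $b_1(G_i)/[G:G_i]$ converges to $\dim H_1(G;\mathcal N(G/K))$. This limit depends only on $G$ and $K$, and equals $\bl1(G)$ if $K=1$.
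\item If $G$ is finitely generated and $K=1$, then $\bl1(G)\ge\limsup b_1(G_i)/[G:G_i]$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite{JZ1}; see \cite[Section 2.4]{FM}}]\label{univ}
If $G$ is finitely generated and residually (locally indicable and amenable), then $\bl1(G)\le b_1(G)$.
\end{thm}

\begin{thm}[\cite{SP}]\label{sp}
Let $N\le H\le\Gamma$ be countable groups, with $N$ normal in $\Gamma$ and $H$ of infinite index. If $\bl0(N)=\bl1(N)=0$ and $\bl2(H)<\infty$, then $\bl2(\Gamma)=0$.
\end{thm}

A group $G$ is \emph{RFRS} if it has a chain $G=G_0\ge G_1\ge\cdots$ with trivial intersection such that each map $G_i\to G_i/G_{i+1}$ factors through a torsion-free abelian group. Such a group is torsion-free, and $\Q G$ embeds in the Linnell division ring $\D(G)$. If $H\le G$ has finite index, then $\D(G)\cong\D(H)\otimes_{\Q H}\Q G$.

Suppose that $H=K\rtimes\langle t\rangle$. The \emph{Novikov rings} are the twisted Laurent series rings $\Nov^{\pm}=\Q K((t^{\pm1}))$. The ring $\D(H)$ is the Ore localisation of $\D(K)[t,t^{-1}]$. So the division ring $\D(K)((t^{\pm1}))$ contains both $\D(H)$ and $\Nov^\pm$. We need the degree zero case of \cite[Theorem 5.2]{Kie}.

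\begin{thm}[Kielak]\label{kielak}
Let $G$ be a non-trivial finitely generated RFRS group, and let $Y$ be a finitely generated $\Q G$-module with $\D(G)\otimes_{\Q G}Y=0$. Then $G$ has a finite-index subgroup $H=K\rtimes\langle t\rangle$, with $t$ of infinite order, such that $\Nov^{\pm}\otimes_{\Q H}Y=0$ for both signs.
\end{thm}

\subsection{Hyperbolic and special groups}

\begin{thm}\label{hyp}
Let $G$ be a torsion-free hyperbolic group.
\begin{enumerate}
\item If $G$ splits as a finite graph of finitely generated free groups with quasiconvex edge groups, then $G$ is virtually compact special \cite[Theorem 13.3]{Wis}.
\item If $G$ is compact special, then its quasiconvex subgroups are virtual retracts, and hence are separable \cite{HW}.
\item A separable quasiconvex subgroup of $G$ is malnormal in some finite-index subgroup of $G$ \cite[Theorem 9.3]{HrW}.
\item If $G$ is non-elementary and $H$ is quasiconvex of infinite index, then $H*\Z$ embeds in $G$ \cite[Theorem 1]{Arz}.
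\item If $G$ is compact special and is neither free nor a surface group, then it has a one-ended quasiconvex subgroup of infinite index \cite[Theorem A]{Wil2}.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Corollary 1.2]{Lin}}]\label{linton}
Let $H$ be a finitely generated free-by-(infinite cyclic) group. If $H$ contains no ascending HNN extension of a non-trivial finitely generated free group, then $H$ is hyperbolic and locally quasiconvex.
\end{thm}

The next statement follows from the malnormal special quotient theorem \cite{Wis,AGM} and Dehn filling \cite{Osi}. Indeed, the filled group is residually finite and contains each $C_i/N_i$.

\begin{thm}\label{msqt}
Let $C_1,\dots,C_l$ be a malnormal family of finitely generated subgroups of a finitely generated free group $A$, and let $A_0\le A$ have finite index. There are finite-index subgroups $\dot C_i\le C_i$ with the following property. For all finite-index normal subgroups $N_i\unlhd C_i$ with $N_i\le\dot C_i$, there is a finite-index normal subgroup $M\unlhd A$ with $M\le A_0$ and $M\cap C_i=N_i$ for every $i$.
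\end{thm}

\begin{defn}
We call a group \emph{tame} if it is torsion-free, hyperbolic and locally quasiconvex, and has a finite-index subgroup that splits as a finite graph of finitely generated free groups.
\end{defn}

Here edge groups are also required to be finitely generated. A tame group has a finite classifying space, has cohomological dimension at most two, and is virtually compact special. Intersections of quasiconvex subgroups are quasiconvex, so finitely generated subgroups of tame groups are tame.

\section{Recognising direct products}\label{s:split}

The proof of Theorem \ref{split} rests on two propositions. The first produces the factors.

\begin{prop}\label{descent}
Let $G$ and $L$ be finitely presented, with $L$ residually finite and $\bl1(L)>0$. Let $\pi\colon\hat G\to\hat L$ be a continuous epimorphism with finitely generated kernel $\RR$, and let $P=G/K$ be the image of $G$ in $\hat L$. Then the image of $K$ is dense in $\RR$, so that $\hat P\cong\hat L$. Moreover, $\bl1(P)>0$.
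\end{prop}

\begin{proof}
Put $c=\bl1(L)$, and fix a chain $(\UU_i)$ of open subgroups of $\hat L$ with trivial intersection. Let $\WW_0$ be an open normal subgroup of $\hat G$ containing the image of $K$. We must show that $m=[\RR:\RR\cap\WW_0]$ equals $1$.

Set $\mathbf V_i=\pi^{-1}(\UU_i)$ and $\WW_i=\WW_0\cap\mathbf V_i$. Both sequences pull back to chains in $G$ with intersection $K$. By Theorem \ref{approx}(1), there is a number $\beta$ with
\[\lim_i\frac{b_1(\mathbf V_i)}{[\hat G:\mathbf V_i]}=\beta=\lim_i\frac{b_1(\WW_i)}{[\hat G:\WW_i]}.\]
Since $\mathbf V_i$ maps onto $\UU_i$, approximation in $L$ gives $\beta\ge c$. The groups $\pi(\WW_i)$ also form a chain in $\hat L$ with trivial intersection, so Lemma \ref{index} gives $\beta\le c/m$. As $c>0$, we get $m=1$.

Finally, $P\cap\UU_i$ is dense in $\UU_i$, so $b_1(P\cap\UU_i)\ge b_1(\UU_i)$. Theorem \ref{approx}(2) gives $\bl1(P)\ge c$.
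\end{proof}

The second proposition is an $L^2$ version of the Baumslag--Roseblade theorem.

\begin{prop}\label{pairs}
Let $G\le P_1\times P_2\times B$ be finitely presented. Suppose that, for $i=1,2$, the group $G$ projects onto $P_i$, the intersection $G\cap P_i$ is infinite, and $\bl1(P_i)>0$. Then the image $H$ of $G$ in $P_1\times P_2$ has finite index.
\end{prop}

\begin{proof}
The group $N=(G\cap P_1)\times(G\cap P_2)$ lies in $H$ and is normal in $P_1\times P_2$. The K\"unneth formula gives $\bl0(N)=\bl1(N)=0$ and $\bl2(P_1\times P_2)>0$. By Theorem \ref{sp}, it suffices to prove that $\bl2(H)<\infty$.

Let $J=G\cap B$, so that $H=G/J$. There is an exact sequence
\[H_2(G;\mathcal N(H))\longrightarrow H_2(H;\mathcal N(H))\longrightarrow\mathcal N(H)\otimes_{\Z H}H_1(J;\Z).\]
The first term has finite dimension, since $G$ is finitely presented. As $N$ centralises $J$, the module $H_1(J;\Z)$ is a quotient of a direct sum of copies of $\Z[H/N]$. We have $\dim\mathcal N(H)\otimes_{\Z H}\Z[H/N]=\bl0(N)=0$. So the last term has dimension zero, and the middle term has finite dimension.
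\end{proof}

\begin{thm}[Theorem \ref{split}]\label{split2}
Let $G,L_1,\dots,L_n$ be finitely presented and residually finite, with $\bl1(L_i)>0$. If $\hat G\cong\prod_i\hat{L_i}\times\hat\Z^k$, then $G\cong\prod_iP_i\times\Z^k$, where $P_i$ is the image of $G$ in $\hat{L_i}$, and $\hat{P_i}\cong\hat{L_i}$.
\end{thm}

\begin{proof}
Proposition \ref{descent} gives $\hat{P_i}\cong\hat{L_i}$ and $\bl1(P_i)>0$. It also shows that $K_j=\ker(G\to P_j)$ has dense image in $\hat{L_i}$ whenever $i\ne j$. By Lemma \ref{abelian} and residual finiteness, we may regard $G$ as a profinitely dense subgroup of $\Pi=\prod_iP_i\times\Z^k$.

Consider the left-normed commutator subgroup
\[M_1=[G,G,K_2,\dots,K_n].\]
It projects trivially to $\Z^k$ and to $P_j$ for $j\ne1$, so it lies in $G\cap P_1$. Its closure is the $(n+1)$st term of the closed lower central series of $\hat{L_1}$. That term is infinite, since otherwise $L_1$ would be virtually nilpotent and $\bl1(L_1)$ would vanish. Hence $G\cap P_1$ is infinite, and by symmetry so is every $G\cap P_i$.

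By Proposition \ref{pairs}, the image of $G$ in $P_i\times P_j$ has finite index for all $i\ne j$. Being dense, this image is all of $P_i\times P_j$. So $K_j$ projects onto $P_1$ for $j\ne1$, and therefore $M_1=\gamma_{n+1}(P_1)$. By symmetry, $G$ contains $\gamma_{n+1}(\Pi)$. Every subgroup of a finitely generated nilpotent group is profinitely closed, so $G$ is closed in $\Pi$. Thus $G=\Pi$.
\end{proof}

\section{Subgroups of pro-$p$ free and surface groups}\label{s:prop}

The aim of this section is to show that a finitely generated, residually-$p$ group with the pro-$p$ completion of $S$ is tame.

\subsection{Virtual maps to $\Z$}

We write $I_G$ for the augmentation ideal of $\Q G$. Modules are left modules.

\begin{prop}\label{kernel}
A non-trivial finitely generated RFRS group $G$ has a finite-index subgroup $H=K\rtimes\Z$ such that $K$ is the free product of a finitely generated group and a free group.
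\end{prop}

\begin{proof}
Put $M=I_G$. Choose elements of $M$ that form a basis of $\D(G)\otimes M$. They freely generate a submodule $E$, and $Y=M/E$ satisfies $\D(G)\otimes Y=0$. Let $H=K\rtimes\langle t\rangle$ be given by Theorem \ref{kielak}. Write $E=(\Q H)^s$, and grade free $\Q H$-modules by the exponent of $t$.

We first check that $Y$ is finitely generated over $\Q K$. Write $Y=(\Q H)^l/J$. Since $\Nov^+\otimes Y=0$, each basis vector is a $\Nov^+$-combination of elements of $J$. Truncating the coefficients shows that it is congruent modulo $J$ to an element supported in degrees $[1,q]$, for some $q$. Using $\Nov^-$ and increasing $q$, it is also congruent to an element supported in degrees $[-q,-1]$. By induction on the degree, $Y$ is spanned by the elements of degree in $[-q,q]$. Hence $M=M_0+E$ for some finitely generated $\Q K$-submodule $M_0$.

The map $\Nov^\pm\otimes E\to\Nov^\pm\otimes M$ is onto. It is also injective: $E$ is free, and the map becomes an isomorphism after extending scalars to $\D(K)((t^{\pm1}))\supset\D(H)$. We obtain $\Q H$-linear maps
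\[\iota_\pm\colon M\longrightarrow(\Nov^\pm)^s\]
that restrict to the natural inclusions on $E$. Choose $a\ge0$ such that $\iota_+(M_0)$ is supported in degrees at least $-a$, and $\iota_-(M_0)$ in degrees at most $a$.

Write $E=E_{\rm in}\oplus E_{\rm out}$, where $E_{\rm in}$ is the part of degree in $[-a,a]$ and $E_{\rm out}$ is the rest. Send $x\in M$ to the sum of the terms of $\iota_+(x)$ of degree less than $-a$ and the terms of $\iota_-(x)$ of degree greater than $a$. This is a finite sum. It defines a $\Q K$-linear retraction $M\to E_{\rm out}$ that kills $M_0+E_{\rm in}$. Therefore
\[M=(M_0+E_{\rm in})\oplus E_{\rm out}\]
is the direct sum of a finitely generated and a free $\Q K$-module.

The ideal $I_K$ is a $\Q K$-direct summand of $M$. So there are $\Q K$-linear maps
\[\alpha\colon I_K\to E_{\rm out},\qquad\beta\colon E_{\rm out}\to I_K\]
such that the image of $\mathrm{id}-\beta\alpha$ lies in a finitely generated submodule of $I_K$. This submodule lies in $\Q K\cdot I_{K_0}$ for some finitely generated $K_0\le K$.

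The map $\delta(g)=\alpha(g-1)$ is a derivation from $K$ to a free module. By the almost stability theorem \cite[III.8.5 and IV.2.5]{DD}, the group $K$ acts on a tree with finite, hence trivial, edge stabilisers such that $\delta$ is inner on every vertex stabiliser $K_v$. Say $\delta(g)=(1-g)x$ for $g\in K_v$. Then
\[(g-1)(1+\beta(x))\in\Q K\cdot I_{K_0}\qquad\text{for all }g\in K_v.\]
The image of $1+\beta(x)$ in $\Q[K/K_0]$ is thus fixed by $K_v$, and it is non-zero because its augmentation is $1$. So $K_v$ has a finite orbit in $K/K_0$. In other words, every orbit of vertices contains some $v$ such that $K_v\cap K_0$ has finite index in $K_v$.

By Grushko's theorem, $K_0$ has only finitely many orbits of vertices with non-trivial stabiliser, and these stabilisers are finitely generated. The same is then true of $K$, and Bass--Serre theory finishes the proof.
\end{proof}

\subsection{Pro-$p$ completions}

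Fix an odd prime $p$. The group $S_{\hp}$ is a non-abelian free pro-$p$ group, unless $S$ is an orientable surface group, in which case it is a Demushkin group. Its open subgroups are the pro-$p$ completions of the corresponding subgroups of $S$, and its closed subgroups of infinite index are free pro-$p$ \cite{Ser}. Consequently every closed subgroup has torsion-free abelianisation. A non-trivial finitely generated closed subgroup is either $\Z_p$ or the pro-$p$ completion of a non-abelian free or surface group.

\begin{lem}\label{abstract}
Let $H$ be a finitely generated abstract subgroup of $S_{\hp}$.
\begin{enumerate}
\item $H$ is RFRS and residually (locally indicable and amenable).
\item If $H$ is dense, then $\bl1(H)\ge-\chi(S)$.
\item If $H$ is non-abelian, then $\bl1(H)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $(\UU_i)$ be the Frattini series of the closure $\overline H$. The map $\UU_i\to\UU_i/\UU_{i+1}$ factors through the torsion-free abelianisation of $\UU_i$, so the chain $(H\cap\UU_i)$ shows that $H$ is RFRS. The closed derived series of $\overline H$ has torsion-free abelian factors and trivial intersection. This proves (1).

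If $H$ is dense, then $b_1(H\cap\UU_i)\ge b_1(S\cap\UU_i)\ge-\chi(S)[S_{\hp}:\UU_i]$, and (2) follows from Theorem \ref{approx}(2). For (3), apply (2) inside $\overline H$.
\end{proof}

\begin{thm}\label{para}
Let $P$ be a finitely generated, residually-$p$ group with $P_{\hp}\cong S_{\hp}$. Then $P$ is tame and $\chi(P)=\chi(S)$.
\end{thm}

\begin{proof}
We regard $P$ as a subgroup of $S_{\hp}$. Suppose that $P$ contains $A\cong\Z^2$. Then $\overline A\cong\Z_p$. Choose an open normal subgroup $\mathbf N$ not containing $\overline A$, and put $\UU=\overline A\,\mathbf N$. The group $\overline A$ maps onto the non-trivial cyclic group $\UU/\mathbf N$. It therefore maps non-trivially, and hence injectively, to the torsion-free group
\[\UU^{\rm ab}=H_1(P\cap\UU;\Z)\otimes\Z_p.\]
Thus $A$ embeds in $H_1(P\cap\UU;\Z)$, and $A\otimes\Z_p\cong\Z_p^2$ embeds in $\UU^{\rm ab}$. But the image of $A\otimes\Z_p$ is that of $\overline A\cong\Z_p$, a contradiction. Together with Lemma \ref{abstract}(3), this shows that every finitely generated subgroup of $P$ with $\bl1=0$ is cyclic.

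An ascending HNN extension of a non-trivial $d$-generated group is not cyclic. It has $(d+1)$-generated subgroups of every finite index, so it has $\bl1=0$. Hence $P$ contains no such extension.

Let $H=K\rtimes\langle t\rangle\le P$ be given by Proposition \ref{kernel}. By the theorems of Grushko and Kurosh, $K=K_1*\dots*K_l*F$, where $F$ is free, the $K_i$ are finitely generated, non-cyclic and freely indecomposable, and $t$ permutes their conjugacy classes. If $l\ge1$, some element outside $K$ normalises $K_1$, and $P$ contains $K_1\rtimes\Z$. This has just been excluded, so $K$ is free.

By Theorem \ref{linton}, $H$ is hyperbolic and locally quasiconvex, and so is $P$. Since $H$ is finitely presented, it is an HNN extension whose base and associated subgroups are finitely generated subgroups of $K$ \cite{BS}. Thus $P$ is tame.

Finally, free-by-cyclic groups have $\bl2=0$ (see \cite{Fis}), so $\chi(P)=-\bl1(P)$. Approximation along the Frattini series of $S_{\hp}$ gives $\bl1(P)=\bl1(S)=-\chi(S)$.
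\end{proof}

\section{Virtual second homology of tame groups}\label{s:hom}

In this section all homology and cohomology has coefficients in $\F_2$. We write $\vb_2(G)$ for the supremum of $\dim H_2(H;\F_2)$ over the finite-index subgroups $H\le G$.

\begin{thm}\label{vb}
Let $P$ be a tame group. If $\vb_2(P)=0$, then $P$ is free. If $\vb_2(P)=1$, then $P$ is a surface group.
\end{thm}

A non-free tame group carries a non-zero locally finite $2$-cycle. The work lies in making such a cycle periodic.

\subsection{Linear shifts}

Let $A$ be a finitely generated free group. A \emph{linear shift} over $A$ is the dual $Y^*=\mathrm{Hom}_{\F_2}(Y,\F_2)$ of a finitely presented $\F_2A$-module $Y$, with the topology of pointwise convergence. A point is \emph{periodic} if its orbit is finite. Part (2) below is the known residual finiteness of such modules (compare \cite{RR}).

\begin{lem}\label{shift}
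Fix a basis of $A$. Let $Y^*$ be a linear shift over $A$, and let $\mathcal E\subset Y$ be finite.
\begin{enumerate}
\item There are a finite subspace $Y_0\supset\mathcal E$ and, for each basis element $s$, a subspace $R_s\le Y_0^*\times Y_0^*$ projecting onto both factors, with the following property. The formula $x_z(g)(y)=z(gy)$ defines a bijection $z\mapsto x_z$ from $Y^*$ onto the set of maps $x\colon A\to Y_0^*$ such that $(x(g),x(gs))\in R_s$ for all $g$ and $s$.
\item Periodic points are dense in $Y^*$.
\end{enumerate}
\end{lem}

\begin{proof}
Present $Y$ as a quotient of $(\F_2A)^l$. Let $Y_0$ be the image of the span of a ball that is large enough to support the relators and lifts of the elements of $\mathcal E$. Let $R_s$ be the set of pairs $(x_z(1),x_z(s))$ with $z\in Y^*$. A map $x$ obeying the constraints gives functionals on the translates of this ball, and those on adjacent balls agree on their overlap. They patch to a functional on $(\F_2A)^l$ that kills every translate of every relator. This proves (1).

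The relation $R_s$ is a regular bipartite graph, so it contains the graph of a permutation of $Y_0^*$. These permutations define a right action of $A$ on $Y_0^*$. For any $w\in Y_0^*$, the map $g\mapsto wg$ is a periodic point with value $w$ at the identity. Since $\mathcal E$ is arbitrary, (2) follows.
\end{proof}

Let $\T$ be the Cayley tree of $A$. A colouring of the vertices of a subtree of $\T$ by $Y_0^*$ is \emph{admissible} if it obeys the constraints $R_s$ along the edges of that subtree. Since $R_s$ projects onto both factors, every admissible colouring of a subtree extends to $\T$.

\subsection{Periodic cycles}

\begin{prop}\label{periodic}
Let $G$ act without inversions on a tree $T$, with one orbit of edges and with finitely generated free vertex and edge stabilisers. Suppose that the stabilisers of distinct edges intersect trivially. If $G$ is not free, then $\vb_2(G)>0$.
\end{prop}

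The edge stabilisers are non-trivial, since $G$ is not free. Realise the splitting by a finite graph of finite graphs. Its universal cover $X$ is a contractible, locally finite $2$-complex, built from trees $X_v$ and strips $X_e\times[0,1]$.

Let $\Sigma$ be the space of all cellular $2$-cycles of $X$, with infinite support allowed. An element of $\Sigma$ is a family $(z_e)$, where $z_e$ is a possibly infinite $1$-cycle in $X_e$ and
\begin{equation}\label{cycle}
\sum_{e\ni v}z_e=0\quad\text{in }X_v\text{, for every vertex }v\text{ of }T.
\end{equation}
The group $G$ is torsion-free and not free, so $\mathrm{cd}_{\F_2}(G)=2$ by Dunwoody's theorem \cite[Chapter IV]{DD}. Hence $\Sigma=H^2(G;\F_2G)^*$ is non-zero. It suffices to find a non-zero element of $\Sigma$ with finite orbit, since such an element descends to a non-zero $2$-cycle in a finite cover of $G\backslash X$.

Let $\Sigma_e$ be the image of $\Sigma$ under $z\mapsto z_e$. Let $\Sigma_v$ be the set of families in $\prod_{e\ni v}\Sigma_e$ satisfying \eqref{cycle} at $v$. The projection $\Sigma_v\to\Sigma_e$ is onto for every $e\ni v$. We proceed in three steps.

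\begin{itemize}
\item[(Step 1)] The spaces $\Sigma_e$ and $\Sigma_v$ are linear shifts (Claim \ref{c1}).
\item[(Step 2)] Some non-zero cycle is periodic along every strip (Claim \ref{c2}).
\item[(Step 3)] Finite covers of the vertex spaces can be glued so as to carry such a cycle.
\end{itemize}

The first step is close to the analysis of half-spaces by Shepherd and Stark \cite{SS}.

\begin{claim}\label{c1}
The spaces $\Sigma_e$ and $\Sigma_v$ are linear shifts over $G_e$ and $G_v$ respectively.
\end{claim}

\begin{proof}
The tree $X_e\times\{1/2\}$ cuts $X$ into two contractible half-spaces $X^\pm$. A cycle $y$ in $X_e$ lies in $\Sigma_e$ exactly when it bounds a possibly infinite $2$-chain in each of them. By duality, this means that $y$ annihilates the images $J^\pm$ of the restriction maps $H^1_c(X^\pm)\to H^1_c(X_e)$. The $\F_2G_e$-module $H^1_c(X_e)$ is finitely presented. So, for $\Sigma_e$, it is enough to prove that $J^\pm$ is finitely generated.

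Every compactly supported $1$-cocycle on $X^\pm$ is the coboundary of a set of vertices. The sets of vertices with finite coboundary form a Boolean ring, which is generated by a $G_e$-invariant nested family \cite[Theorem II.2.20]{DD}. The product of two nested sets $a,b$ is one of $0$, $a$, $b$ and $1+a+b$. So this family, together with $1$, spans the ring linearly.

Restrict these sets to $X_e$. The resulting class in $H^1_c(X_e)$ depends only on the clopen set of ends that a set determines, and it vanishes when that clopen set is empty or everything. Thus $J^\pm$ is spanned by a $G_e$-invariant nested family of proper non-empty clopen subsets of $\partial G_e$.

This family has finitely many orbits. That is clear if $G_e$ is cyclic, so suppose that it has rank $r\ge2$. By north--south dynamics, each member of the family has trivial stabiliser, and each non-empty clopen set properly contains a translate of it. The tree dual to any finite union of orbits is therefore a $G_e$-tree with trivial edge stabilisers, in which every vertex with trivial stabiliser has valence at least three. Such a tree has at most $3r-3$ orbits of edges.

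We conclude that $\Sigma_e=Y_e^*$, where $Y_e=H^1_c(X_e)/(J^++J^-)$ is finitely presented. Then $\Sigma_v$ is the dual of
\[Y_v=\mathrm{coker}\Big(H^1_c(X_v)\longrightarrow\bigoplus_{e\ni v}Y_e\Big).\]
The source is finitely generated over $\F_2G_v$, and the target is a finite sum of modules induced from finitely presented ones. So $Y_v$ is finitely presented.
\end{proof}

\begin{claim}\label{c2}
There are finite-index normal subgroups $G'_e\unlhd G_e$, with $G'_{ge}=gG'_eg^{-1}$, and a non-zero $z\in\Sigma$ such that $z_e$ is $G'_e$-invariant for every edge $e$.
\end{claim}

\begin{proof}
Fix a vertex $v$ and representatives of the $G_v$-orbits of edges at $v$. Apply Lemma \ref{shift}(1) to $Y_v$, with $\mathcal E$ containing the images of generators of $Y_{e'}$ for each representative $e'$. This identifies $\Sigma_v$ with the admissible colourings of a Cayley tree $\T$ of $G_v$.

For $e=ge'$ with $g\in G_v$, let $\T_e$ be the convex hull of the coset $gG_{e'}$. The group $G_e$ acts freely and cocompactly on $\T_e$, and the colouring of $\T_e$ determines $z_e$ equivariantly. Each vertex of $\T$ lies in finitely many of the $\T_e$. There is also a bound $\rho$ on the diameter of the intersection of two distinct such subtrees. Indeed, a large intersection would contain two vertices with the same image in both quotient graphs, giving a non-trivial element of both edge stabilisers.

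The admissible colourings of $\T_e$ form a linear shift over $G_e$. Up to the action of $G$, there are only finitely many admissible colourings of $\rho$-balls in the trees $\T_e$. So Lemma \ref{shift}(2) allows us to choose the groups $G'_e$ such that each of these extends to a $G'_e$-invariant admissible colouring of $\T_e$. By the same lemma, we may also assume that $G'_e$ fixes a non-zero element of $\Sigma_e$.

We show that any $y\in\Sigma_{e_0}$, with $e_0\ni v$, extends to an element of $\Sigma_v$ whose other coordinates $z_e$ are all $G'_e$-invariant. Colour $\T_{e_0}$ using an arbitrary extension of $y$ to $\Sigma_v$, and fix a vertex $o\in\T_{e_0}$. List the other edges $e_1,e_2,\dots$ at $v$ so that the distance from $o$ to $\T_{e_i}$ is non-decreasing. Let $o_i$ be the point of $\T_{e_i}$ nearest to $o$. Suppose that we have admissibly coloured the subtree
\[\mathcal S=\bigcup_{j<i}\big([o,o_j]\cup\T_{e_j}\big).\]

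Every $w\in\mathcal S\cap\T_{e_i}$ lies within distance $\rho$ of $o_i$. To see this, note that $[o,w]$ passes through $o_i$. If $w\in[o,o_j]$, the ordering forces $w=o_i$. If $w\in\T_{e_j}$, it forces $o_i\in[o_j,w]\subset\T_{e_j}$, so both points lie in $\T_{e_i}\cap\T_{e_j}$.

Extend the colouring of $\mathcal S$ to $\T$ in any admissible way, and keep it on $\mathcal S\cup[o,o_i]$. On $\T_{e_i}$, use a $G'_{e_i}$-invariant colouring that agrees with this extension on the $\rho$-ball about $o_i$. The two subtrees meet and their colourings agree on the intersection, so the colouring of the union is admissible. Continuing through the list and then extending to $\T$, we obtain the required element of $\Sigma_v$.

Now start with a non-zero $G'_e$-invariant element of one $\Sigma_e$, and extend it outwards in $T$ one vertex at a time.
\end{proof}

The last step uses the malnormal special quotient theorem to match covers along edges, as in Wise's work \cite{Wis}.

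\begin{proof}[Proof of Proposition \ref{periodic}]
Let $\Sigma'$ consist of all $z\in\Sigma$ such that every $z_e$ is $G'_e$-invariant, and let $W_e$ be its image in $\Sigma_e$. This is non-zero by Claim \ref{c2}, and it is finite because it embeds in $H_1(G'_e)$. The families in $\prod_{e\ni v}W_e$ satisfying \eqref{cycle} at $v$ form a linear shift over $G_v$, as in Claim \ref{c1}, and this shift maps onto each $W_e$. By Lemma \ref{shift}(2), there is a finite-index normal subgroup $N_v\unlhd G_v$ whose set $W_v$ of fixed points still maps onto each $W_e$. The space $W_v$ is finite. Here and below, choices are made on orbit representatives and extended $G$-equivariantly.

Representatives of the edge groups at $v$ form a malnormal family in $G_v$. Theorem \ref{msqt} gives finite-index normal subgroups $M_e\unlhd G_e$ and $M_v\unlhd G_v$ such that $M_e\le G'_e$, $M_v\le N_v$, and $M_v\cap G_e=M_e$ whenever $v\in e$. For each vertex or edge $u$, put
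\[\Omega_u=W_u\times(G_u/M_u)\times\{1,\dots,n_u\},\]
with $G_u$ acting diagonally on the first two factors. Choose the integers $n_u$ so that all of these sets have the same cardinality.

If $v\in e$, then $G_e/M_e$ acts freely on both $\Omega_v$ and $\Omega_e$. Both sets map equivariantly onto $W_e$, with all fibres of the same size. The fibres over $w\in W_e$ are thus free $\mathrm{Stab}_{G_e/M_e}(w)$-sets of equal cardinality. So there is a $G_e$-equivariant bijection $\Omega_v\to\Omega_e$ over $W_e$.

Let $\Omega$ be the set of families $(\omega_u)\in\prod_u\Omega_u$ compatible with these bijections. Since $T$ is a tree, $\Omega$ projects bijectively to each $\Omega_u$, so it is a finite $G$-set. Taking the $W_e$-coordinates gives a $G$-equivariant map $\Omega\to\Sigma$. Its image contains a non-zero element because $W_e\ne0$, and this element has finite orbit.
\end{proof}

\subsection{Proof of Theorem \ref{vb}}

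In a group of cohomological dimension at most two, the transfer on $H_2$ to a finite-index subgroup is injective. Combining this with Theorem \ref{hyp}(2), we see that
\begin{equation}\label{mono}
\dim H_2(H)\le\vb_2(P)\qquad\text{for every finitely generated }H\le P.
\end{equation}
A torsion-free group that is virtually a free group, or virtually a surface group, is itself of the same kind. So we may pass to finite-index subgroups of $P$.

Suppose that $\vb_2(P)=0$. By Theorem \ref{hyp}(1)--(3), after passing to a finite-index subgroup, $P$ is a finite graph of finitely generated free groups in which each edge group is malnormal in $P$. We argue by induction on the number of edges. Remove one edge. The remaining one or two graphs of groups have the same properties and, by \eqref{mono}, have $\vb_2=0$. Their fundamental groups are therefore free. Proposition \ref{periodic}, applied to the splitting over the removed edge, shows that $P$ is free.

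Now suppose that $\vb_2(P)=1$, so that $P$ is not free. We may assume that $P$ is compact special. Let $H$ be a finitely generated subgroup of infinite index. If $H$ is not free, the first part gives a finite-index subgroup $H'\le H$ with $H_2(H')\ne0$. By Theorem \ref{hyp}(4), $P$ contains $H'*\Z$ and hence $H'*H'$, contradicting \eqref{mono}. So every such $H$ is free, and $P$ is a surface group by Theorem \ref{hyp}(5). \qed

\section{Fibrations and profinite rigidity}

\subsection{Proof of Theorem \ref{fib}}

\begin{thm}[Theorem \ref{fib}]\label{fib2}
Let $G$ be finitely generated, and let $\pi\colon\hat G\to\hat S$ be a continuous epimorphism with finitely generated kernel $\RR$. Then there is an epimorphism $f\colon G\to S$ with $\ker\hat f=\RR$.
\end{thm}

Fix an odd prime $p$, put $c=-\chi(S)>0$, and let $P=G/K$ be the image of $G$ in $S_{\hp}$. Since $G$ need not be finitely presented, Proposition \ref{descent} is not available. We use Theorem \ref{univ} in place of approximation.

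\begin{claim}\label{c3}
The map $\hat G\to\hat P$ factors as $\theta\circ\pi$, for an epimorphism $\theta\colon\hat S\to\hat P$.
\end{claim}

\begin{proof}
Let $\WW_0$ be an open normal subgroup of $\hat G$ containing the image of $K$, and put $m=[\RR:\RR\cap\WW_0]$. Let $\UU\le\hat S$ be the preimage of an open subgroup of $S_{\hp}$. Set $\WW=\WW_0\cap\pi^{-1}(\UU)$ and $j=[\hat S:\pi(\WW)]$.

The preimage of $\WW$ in $G$ contains $K$, so it maps onto a subgroup $P'\le P$ of index $mj$. Lemma \ref{abstract}, Theorem \ref{univ} and Lemma \ref{index} give
\[cmj\le\bl1(P')\le b_1(P')\le b_1(\WW)\le d+cj+2,\]
where $d$ does not depend on $\UU$. As $j$ can be made arbitrarily large, $m=1$. Hence $\RR$ lies in the closure of the image of $K$, which is the kernel of $\hat G\to\hat P$.
\end{proof}

\begin{claim}\label{c4}
The group $P$ is a free or a surface group, with $\chi(P)=\chi(S)$ and $P_{\hp}\cong S_{\hp}$.
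\end{claim}

\begin{proof}
The composite $\hat S\to\hat P\to S_{\hp}$ is the natural map, and $\theta$ is onto. So $P_{\hp}\cong S_{\hp}$. By Theorem \ref{para}, $P$ is tame and $\chi(P)=\chi(S)$.

Let $P'\le P$ have finite index, and let $S'\le S$ correspond to it under $\theta$. The indices agree, so $\chi(P')=\chi(S')$. Since $\hat{S'}$ maps onto $\hat{P'}$, we have
\begin{align*}
\dim H_2(P';\F_2)&=\chi(P')-1+\dim H_1(P';\F_2)\\
&\le\chi(S')-1+\dim H_1(S';\F_2)=\dim H_2(S';\F_2).
\end{align*}
Thus $\vb_2(P)\le\vb_2(S)\le1$, and Theorem \ref{vb} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fib2}]
We show that $P\cong S$. If $S$ is free, then $\vb_2(P)=0$, so $P$ is free of the same rank.

Let $S$ be a surface group. If $P$ were free, $\theta$ would embed $H^1(P;\F_2)$ as a subspace of $H^1(S;\F_2)$ on which the cup product vanishes. These spaces have dimensions $c+1$ and $c+2$. This is impossible, because the cup product on $H^1(S;\F_2)$ is non-degenerate and $2(c+1)>c+2$. So $P$ is a surface group. It has the same Euler characteristic as $S$ and, since $P_{\hp}\cong S_{\hp}$, the same first Betti number. Hence $P\cong S$.

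Finitely generated profinite groups are Hopfian, so $\theta$ is an isomorphism. The map $f\colon G\to P\cong S$ therefore satisfies $\ker\hat f=\RR$.
\end{proof}

\subsection{Proof of Theorem \ref{rigid} and its corollaries}

\begin{thm}[Theorem \ref{rigid}]\label{rigid2}
Let $\Gamma=S_1\times\dots\times S_n\times\Z^k$, and let $G$ be finitely generated and residually finite with $\hat G\cong\hat\Gamma$. There is an embedding $G\hookrightarrow\Gamma$ inducing an isomorphism of profinite completions. If $G$ is finitely presented, then $G\cong\Gamma$.
\end{thm}

\begin{proof}
Each projection $\hat G\to\hat{S_i}$ has finitely generated kernel. Theorem \ref{fib} gives epimorphisms $f_i\colon G\to S_i$ such that $\hat{f_i}$ is this projection followed by an automorphism of $\hat{S_i}$. Lemma \ref{abelian} completes $(f_1,\dots,f_n)$ to a map $G\to\Gamma$ that induces an isomorphism of completions. This map is injective because $G$ is residually finite.

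If $G$ is finitely presented, Theorem \ref{split} gives $G\cong G_1\times\dots\times G_n\times\Z^k$ with $\hat{G_i}\cong\hat{S_i}$. By Theorem \ref{fib}, there is an epimorphism $G_i\to S_i$ that is injective on completions. As $G_i$ is residually finite, $G_i\cong S_i$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{genus}]
The proof above embeds $G$ in $F\times F'$ as a dense subgroup that projects onto both factors. So $G$ is a fibre product over $Q=F/N$, where $N=G\cap F$. Density gives $\hat Q=1$. Since $G$ is finitely generated and $G/N\cong F'$ is finitely presented, $N$ is finitely normally generated in $G$, and hence in $F$. Thus $Q$ is finitely presented, and it is perfect. The extension $G=N\rtimes F'$ and Hopf's formula now give
\[H_1(G;\Z)\cong H_1(F';\Z)\oplus N/[F,N]\cong H_1(F';\Z)\oplus H_1(F;\Z)\oplus H_2(Q;\Z).\]
The completion determines the abelianisation, so $H_2(Q;\Z)=0$.
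\end{proof}

\begin{proof}[Proof of Corollary \ref{sub}]
(1) Shrinking and discarding factors, we may assume that $\Gamma\le\Z^k\times S_1\times\dots\times S_n$ projects onto each $S_i$ and meets each $S_i$ non-trivially. Finitely presented subgroups of finitely generated residually free groups are separable \cite{BW}. Applying this to the finite-index subgroups of $\Gamma$ shows that $\hat\Gamma$ embeds in $\hat\Z^k\times\prod_i\hat{S_i}$.

We check that $\Gamma\to S_i$ has finitely generated kernel. For this we may factor out $\Gamma\cap\Z^k$ and assume that $k=0$. By \cite{BHMS}, the group $\Gamma$ virtually surjects onto pairs of factors, and contains $\gamma_l(S'_j)$ for some $l$ and some finite-index normal subgroups $S'_j\unlhd S_j$. So the kernel $N$ contains $\prod_{j\ne i}\gamma_l(S'_j)$, with finitely generated, virtually nilpotent quotient. For $j\ne i$, the projection of $N$ to $S_j$ has finite index, and $\gamma_l(S'_j)$ is finitely normally generated in this projection. It follows that $N$ is finitely generated.

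Theorem \ref{fib} now gives maps $f_i\colon G\to S_i$ whose completions are the projections of $\hat\Gamma$, up to automorphisms of the $\hat{S_i}$. Together with the free abelianisation of $G$, they define a homomorphism that is injective on $\hat G$, and hence on $G$.

(2) For $\Gamma=\SB_n$, the maps $f_i$ embed $G$ in $F_2^n$. The closure of $G$ is the kernel of a map $\hat{F_2}^{\,n}\to\hat\Z$ that is onto on each factor. Since $G$ is finitely presented, it is closed in $F_2^n$ by \cite{BW}. So $G$ is normal, and $F_2^n/G$ is a finitely generated abelian group with completion $\hat\Z$. Thus $F_2^n/G\cong\Z$, and each factor maps onto this quotient. As $\mathrm{Aut}(F_2)$ acts transitively on the epimorphisms $F_2\to\Z$, we conclude that $G\cong\SB_n$.
\end{proof}

\section{Further questions}

The kernel of the map $f$ in Theorem \ref{fib} is dense in a finitely generated profinite group, but the examples of \cite{PT} show that it need not be finitely generated. Our proof of Theorem \ref{split} uses commuting normal subgroups, so it does not address the following question.

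\begin{qu}
Let $G$ be a finitely presented, residually finite group with the profinite completion of the fundamental group of a surface bundle over a surface, where base and fibre are closed and hyperbolic. Is $G$ the fundamental group of such a bundle?
\end{qu}

Products of free groups are right-angled Artin groups, which suggests another extension of Theorem \ref{rigid}.

\begin{qu}
Is every right-angled Artin group profinitely rigid among finitely presented, residually finite groups?
\end{qu}

\end{document}
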